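\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\indi}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}
\title[Scaling limit for heavy tailed last passage percolation]{Scaling limit for Heavy Tailed Last Passage Percolation beyond the second moment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On construit la limite d'\'echelle de la percolation de dernier passage poissonienne pour des poids \`a queue lourde d'exposant $\alpha\in[2,\alpha_0]$, o\`u $\alpha_0>2$ est une constante absolue. C'est un probl\`eme variationnel \'energie--entropie renormalis\'e.
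\end{abstract}

\begin{abstract}
The energy--entropy variational problem that describes directed paths among weights of tail exponent $\alpha<2$ has an infinite value when $\alpha>2$. Berger and Torri asked for a renormalized version. We construct it for $2\le\alpha\le\alpha_0$, where $\alpha_0>2$ is an absolute constant. We prove that it is the scaling limit of Poisson last passage percolation with quadratic energy for every weight density with this tail, and that geodesics converge. It is also the limit of the lattice directed polymer in a weak coupling window.
\end{abstract}

\section{Introduction and Notation}

We study the fluctuations of last passage times when the weights have a power tail of exponent $\alpha\ge2$. For Wigner matrices, Auffinger, Ben Arous and P\'ech\'e \cite{ABP} showed that the largest entries keep control of the top eigenvalues past the threshold $\alpha=2$. They cut the entries at an intermediate level, estimate the lower part collectively, and treat the upper part by Poisson convergence. We use this separation of scales to construct a scaling limit whose existence was left open by Berger and Torri \cite[Section 2.5.2]{BT}.

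Let $\Pi$ be a Poisson process of points $(t,x,w)\in\R\times\R\times(0,\infty)$ with intensity $dt\,dx\,\nu(dw)$. We call $t$ the time and $w$ the weight. A path is a function $\pi\in H^1([s,t])$. It collects the points of its graph with times in $(s,t)$. Its \emph{value} is the total collected weight minus its energy $\int\pi'^2$. For $p=(s,x)$ and $q=(t,y)$ with $s<t$, let $L(p,q)$ be the largest value of a path from $p$ to $q$. We write $q=(t,*)$ when the endpoint is free. Set $o=(0,0)$, $L_t=L(o,(t,0))$ and
\[
\chi=\frac{3}{2\alpha-1},\qquad \xi=\frac{1+\chi}{2}=\frac{\alpha+1}{2\alpha-1}.
\]
This is the model behind the Burgers equation with Poisson forcing \cite{BCK} and entropy-controlled last passage percolation \cite{BT2}.

We first take $\nu(dw)=\alpha w^{-\alpha-1}dw$ on $(0,\infty)$, and let $L^\epsilon$ be the passage time that uses only weights larger than $\epsilon$.

\begin{theorem}\label{thm1}
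There is an absolute constant $\alpha_0\in(2,5/2]$ with the following property. For $2\le\alpha\le\alpha_0$ there is $\gamma>0$ such that, for all $p=(s,x)$ and all $q=(t,y)$ or $(t,*)$ with $s<t$, the limit
\[
\cL(p,q)=\lim_{\epsilon\to0}\Big(L^\epsilon(p,q)-\gamma\,(t-s)\int_\epsilon^1u^{-1/\chi}\,du\Big)
\]
exists in probability and is finite. Moreover $\Pro(\cL(o,(1,0))>a)\asymp a^{1/2-\alpha}$ as $a\to\infty$.
\end{theorem}

The counterterm is logarithmic for $\alpha=2$ and a power of $\epsilon$ for $\alpha>2$. The limit does not depend on the details of the weight distribution.

\begin{theorem}\label{thm2}
Let $2\le\alpha\le\alpha_0$, and let $\nu$ be a finite measure with a density $f(w)\sim\alpha w^{-\alpha-1}$ as $w\to\infty$. There are constants $a_n$ such that, as the real parameter $n$ tends to infinity,
\[
n^{-\chi}\Big(L\big((ns,n^\xi x),(nt,n^\xi y)\big)-a_n(t-s)\Big)\longrightarrow\cL\big((s,x),(t,y)\big)
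\]
in the sense of finite dimensional distributions. Free endpoints are allowed.
\end{theorem}

\begin{corollary}\label{cor1}
In Theorem \ref{thm2}, suppose that $\alpha>2$. Then $g=\lim_n\E L_n/n$ is finite, and
\[
\frac{L_n-gn}{n^{\chi}}\longrightarrow\cL(o,(1,0))-\frac{\gamma\chi}{1-\chi}\qquad\text{in distribution.}
\]
\end{corollary}

\begin{corollary}\label{cor2}
In Theorem \ref{thm2}, let $\pi_n$ be the optimal path from $o$ to $(n,0)$. The finite dimensional distributions of $(n^{-\xi}\pi_n(nt))_{0<t<1}$ converge. The limit depends only on $\alpha$, and none of its marginals is a constant.
\end{corollary}

One comment on earlier work is in order. The exponents $\chi$ and $\xi$ were predicted for $2<\alpha<5$ in the physics literature, see Zhang \cite{Zha}, Krug \cite{Kru} and Biroli, Bouchaud and Potters \cite{BBP}. The known variational limits concern $\alpha<2$. They are due to Hambly and Martin \cite{HM} for last passage percolation, and to Auffinger and Louidor \cite{AL} and Berger and Torri \cite{BT,BT2} for polymers. Dey and Zygouras \cite{DZ} treat larger $\alpha$, at couplings so weak that the polymer is diffusive. Ganguly, Ginsburg and Nam \cite{GGN} proved superlinear growth and concentration at $\alpha=2$. Baslingker, Spivak and Vir\'ag \cite{BSV1,BSV2} found the order of growth of the mean and the exact condition for it to be linear. None of these works gives a limit law in the superdiffusive regime with $\alpha\ge2$.

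Berger and Torri phrased their question for the lattice polymer at weak coupling. Our last result identifies $\cL$ as the limit they were looking for, up to normalization. Let $S$ be simple random walk on $\mathbb Z$, with law $\mathbf P$. Let $\omega(i,x)$ be i.i.d.\ with $\Pro(\omega>u)=u^{-\alpha}$ for $u\ge1$. Put $Z_n=\mathbf E\exp(\beta_n\sum_{i=1}^n\omega(i,S_i))$, and define $b_n$ by $\beta_n^\alpha n^{3/2}=\sqrt2\,b_n^{\alpha-1/2}$.

\begin{theorem}\label{thm3}
Let $2\le\alpha\le\alpha_0$. If $b_n/\log n\to\infty$ and $b_n\le(\log n)^{11/10}$, then there are constants $a_n'$ such that $(\log Z_n-a_n')/b_n$ converges in distribution to $\cL(o,(1,*))$.
\end{theorem}

These results do not cover the whole conjectured picture. The predicted range is $\alpha<5$, while our $\alpha_0$ is close to $2$ and we have not computed it. For the lattice polymer, convergence is also expected when $b_n$ is a power of $n$, and we do not prove this.

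The paper is organized as follows. Section \ref{recall} recalls the case $\alpha<2$ and explains what changes. Section \ref{main} proves that the small weights may be replaced by a constant. Theorems \ref{thm1} and \ref{thm2} and the corollaries are deduced in Section \ref{limit}, and Theorem \ref{thm3} in Section \ref{polymer}.

\section{The variational problem when $1/2<\alpha<2$.}\label{recall}

Write $\En(p,q)=(y-x)^2/(t-s)$. The model has three symmetries, valid for every $\alpha$.
\begin{itemize}
\item[(S1)] A shear $(t,x,w)\mapsto(t,x+k(t),w)$ preserves the law of $\Pi$. Taking $k$ affine shows that $L(p,q)+\En(p,q)$ has the law of $L_{t-s}$.
\item[(S2)] The map $(t,x,w)\mapsto(at,x/a,w)$ preserves the law of $\Pi$ and divides energies by $a^3$.
\item[(S3)] The map $(t,x,w)\mapsto(t/\tau,x/\tau^\xi,w/\tau^\chi)$ divides values by $\tau^\chi$. It changes a weight density $f(w)$ into $\tau^{\chi(\alpha+1)}f(\tau^\chi w)$, so it preserves $\alpha w^{-\alpha-1}$.
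\end{itemize}

For $1/2<\alpha<2$, the increasing limit of $L^\epsilon$ is finite \cite[Theorem 2.4]{BT2}. The following heuristic explains this, and describes our strategy. By (S3), a geodesic of unit duration collects about $K=\epsilon^{-1/\chi}$ weights of order $\epsilon$. They contribute $K\epsilon=K^{1-\chi}$. When $\alpha<2$ we have $\chi>1$, and the small weights can be discarded.

When $\alpha\ge2$ these contributions are not summable over dyadic $\epsilon$, and we must show that they are nearly deterministic. Concentration in the small weights alone is not enough. The large weights bend the geodesic, and might change the rate at which it collects small ones. We prove that this rate forgets the large scales at a polynomial speed $K^{-\kappa}$. The exponent $\kappa$ stays bounded below as $\alpha\downarrow2$, whereas $1-\chi$ tends to $0$.

The loss of memory comes from a Doeblin argument. At each scale, and whatever happens outside a time interval, two heavy points pin the geodesic inside it with probability bounded below. Convergence of the environment seen from a geodesic was proved for the exactly solvable exponential model in \cite{MSZ}. Here the heavy tail takes the place of solvability.

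\section{Last passage times when $2\le\alpha\le3$.}\label{main}

\subsection{Truncation}
We call $\nu$ \emph{$m$-admissible} if it has a density $f$, if $\nu((0,1])\le m$, and if
\begin{equation}\label{adm}
\tfrac12\,\alpha w^{-\alpha-1}\le f(w)\le2\,\alpha w^{-\alpha-1}\qquad\text{for }w>1.
\end{equation}
In this section $\nu$ is $m$-admissible and $2\le\alpha\le3$, so that $3/5\le\chi\le1$. The constants $c,C$ are absolute, and $C_m$ depends only on $m$. In particular, no constant depends on $\alpha$. We set $\|V\|=(\E\min(V^2,1))^{1/2}$. This satisfies the triangle inequality and metrizes convergence in probability.

\begin{prop}\label{trunc}
There are absolute constants $\delta>0$ and $\alpha_0\in(2,5/2]$ such that the following holds for $2\le\alpha\le\alpha_0$. Let $T=L(o,q)$ with $q=(\tau,0)$ or $(\tau,*)$, and let $T'$ be the same quantity with all weights $\le1$ deleted. There is a number $\cc\ge0$, depending only on $\nu$, such that for all $\tau\ge1$
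\[
\Big\|\frac{T-T'-\cc\tau}{\tau^\chi}\Big\|+\frac{|\E(T-T')-\cc\tau|}{\tau^\chi}\le C_m\tau^{-\delta}.
\]
\end{prop}

The theorems will follow by applying this to one dyadic band of weights after another and summing a geometric series. The rest of the section is its proof. We often use the Mecke formula \cite[Chapter 4]{LP}: the mean of $\sum_{z\in\Pi}h(z,\Pi\setminus z)$ is the integral of $\E h(z,\Pi)$ against the intensity, and likewise for tuples of distinct points.

\subsection{Bounding the light weights}
For bounded $\varphi\ge0$, let $L^\varphi$ be the passage time with each weight $w$ replaced by $\varphi(w)$. Define
\[
g(\varphi)=\sup_{t>0}\frac{\E L^\varphi_t}{t},\qquad\Lambda(\varphi,\lambda)=\sup_{t>0}\frac{\log\E e^{\lambda L^\varphi_t}}{\lambda t}.
\]
By superadditivity, both suprema are limits as $t\to\infty$. Both $L^\varphi$ and $g(\varphi)$ are convex and nondecreasing in $\varphi$. Also $\Lambda$ is nondecreasing in $\lambda>0$, and $g\le\Lambda$.

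Part (b) of the next lemma is a form of Maurey's convex infimum convolution inequality \cite{Mau}; see \cite{GHP} for Poisson versions.

\begin{lem}\label{tools}
\begin{itemize}
\item[(a)] If $\varphi$ vanishes on $B$ and $\psi\le\varphi+h\indi_B$, then
\[\Lambda(\psi,\lambda)\le\Lambda(\varphi,\lambda)+C\lambda^{-4/3}\big(\nu(B)e^{\lambda h}\big)^{2/3}.\]
\item[(b)] If $\lambda\varphi\le1$, then $\lambda^{-1}\log\E e^{\lambda L_t^\varphi}\le\E L_t^{\varphi+\lambda\varphi^2}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Cut a path at its $j$ points with weights in $B$. The passage times $L^\varphi$ between consecutive cuts are independent. Apply the Mecke formula and (S1), and drop the energy of the last piece. For every $\mu>0$ we get
\[
\E e^{\lambda L^\psi_t}\le e^{(\lambda\Lambda(\varphi,\lambda)+\mu)t}\sum_{j\ge0}\Big(\nu(B)e^{\lambda h}\int_0^\infty\!\!\int_\R e^{-\lambda x^2/s-\mu s}\,dx\,ds\Big)^j .
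\]
The integral equals $\frac\pi2\lambda^{-1/2}\mu^{-3/2}$. Choose $\mu$ so that the ratio of the series is $1/2$, and let $t\to\infty$.

(b) Let $F(x)=\max_A(a_A+\sum_{i\in A}x_i)$, over a family of subsets of $\{1,\dots,N\}$. Let $\eta_i$ be independent Bernoulli variables with means $p_i$, and let $z_i>0$. We claim that
\[
\log\E\exp F\big((z_i\eta_i)_i\big)\le\E F\big(((e^{z_i}-1)\eta_i)_i\big).
\]
By induction on $N$, it suffices to prove this for one variable and a convex, nondecreasing, $1$-Lipschitz function $H$ with $H(0)=0$. Write $H(z)=sz$ with $s\in[0,1]$. The left side is at most $p(e^{sz}-1)\le ps(e^z-1)\le pH(e^z-1)$, as claimed.

Now restrict $\Pi$ to a bounded region, and approximate the process with marks $\varphi(w)$ by Bernoulli processes on finer and finer grids. The passage time is a.s.\ continuous in the configuration, and is bounded by a multiple of the number of points. So the inequality passes to the limit. Enlarge the region by monotone convergence, and use $e^z-1\le z+z^2$ on $[0,1]$.
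\end{proof}

Let $\varphi_k(w)=w\indi_{w\le2^k}$, $g_k=g(\varphi_k)$, $t_k=2^{k/\chi}$ and $r_k=2^k/t_k$. The sequence $r_k$ is nonincreasing. By Lemma \ref{tools}(a), adding the band $B_k=(2^k,2^{k+1}]$ at $\lambda=2^{-k}$ raises $\Lambda$ by at most $Cr_k$. In particular $g_k\le C_m+Ck$.

\begin{lem}\label{bulk}
There is $k_0=k_0(m)$ such that for $k\ge k_0$:
\begin{itemize}
\item[(a)] $\Lambda(\varphi_k,2^{-k})\le g(\varphi_k+2^{-k}\varphi_k^2)\le g_k+Cr_k$, and $g_{k+1}\le g_k+Cr_k$;
\item[(b)] $\E L_t^{\varphi_k}\ge g_kt-C2^k$ for all $t\le t_k$.
\end{itemize}
\end{lem}

\begin{proof}[Proof of (a)]
Let $d_k=g(\varphi_k+2^{-k}\varphi_k^2)-g_k$. Lemma \ref{tools}(b) gives $\Lambda(\varphi_k,2^{-k})\le g_k+d_k$. For $0\le j<k$ set
\[
\psi_j=\varphi_k+100\cdot2^j\indi_{B_j},\quad\theta_j=2^{j-k}/25,\qquad\psi_{-1}=\varphi_k+100\varphi_0,\quad\theta_{-1}=2^{-k}/100.
\]
Then $\sum\theta_j\le1$ and $\varphi_k+2^{-k}\varphi_k^2\le(1-\sum\theta_j)\varphi_k+\sum\theta_j\psi_j$.

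To bound $g(\psi_j)$, start from $\varphi_j$ and add the bands $B_j,\dots,B_{k-1}$, halving $\lambda$ after each one. This gives $g(\psi_j)\le g_j+d_j+C(k-j)r_j$. In the same way $g(\psi_{-1})\le C_m+Ck$. We have $g_j\le g_k$ and $2^{j-k}r_j/r_k\le2^{-(k-j)/3}$. Convexity therefore yields
\[
\frac{d_k}{r_k}\le C+C_m(k+1)2^{-k/3}+\frac1{25}\sum_{j<k}2^{-(k-j)/3}\,\frac{d_j}{r_j}.
\]
Since $\frac1{25}\sum_{i\ge1}2^{-i/6}<\frac12$, induction gives $d_k/r_k\le C+C_m2^{-k/6}$. Adding one more band gives the bound on $g_{k+1}$.
\end{proof}

\begin{proof}[Proof of (b)]
We use coarse graining, in the spirit of Alexander \cite{Ale}. Let $A_k=\sup_{t\le t_k}(g_kt-\E L^{\varphi_k}_t)$. Fix a large $k$ and drop the superscript $\varphi_k$. Put $\sigma=t_{k-3}$, $h^2=2^{k-3}\sigma$ and $\lambda=2^{-k-1}$. By (a),
\[
\E L_s-h^2/\sigma\ge g_ks-A'\quad\text{for }s\le\sigma,\qquad\text{where }A'=A_{k-3}+C2^k.
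\]
Let $t\le t_k$ and $\Delta=g_kt-\E L_t$. If $t\le4\sigma$, superadditivity gives $\Delta\le4A'$.

Otherwise, for $z\in\mathbb Z$, let $V_z$ be the maximum of $L((0,x),(t-2\sigma,y))$ over $x\in[0,h]$ and $y\in[zh,zh+h]$. Cutting a long path at the multiples of $t-2\sigma$ shows that
\[
e^{\lambda g_k(t-2\sigma)}\le\sum_z\E e^{\lambda V_z}.
\]
Prolong the maximizer for $V_z$ optimally to $(-\sigma,0)$ and $(t-\sigma,zh)$. The two new pieces lie in independent time intervals. By Jensen's inequality and (S1),
\[
\E e^{\lambda V_z}\le e^{-2\lambda(g_k\sigma-A')}\,e^{-\lambda z^2h^2/t}\,\E e^{\lambda L_t}.
\]
The function $\varphi_k+\lambda\varphi_k^2$ is the average of $\varphi_k$ and $\varphi_k+2^{-k}\varphi_k^2$. So Lemma \ref{tools}(b) and part (a) give $\lambda^{-1}\log\E e^{\lambda L_t}\le g_kt-\Delta/2+C2^k$. Since $\lambda h^2/t\ge c$, these inequalities combine to $\Delta\le4A'+C2^k$.

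Thus $2^{-k}A_k\le\frac12\,2^{-(k-3)}A_{k-3}+C$. Iterate this, bound the initial terms by $A_j\le g_jt_j$, and increase $k_0$.
\end{proof}

Fix $\tau_0=\tau_0(m)\ge\max(3,2^{5k_0/3})$. A \emph{slab} is the product of $\R$ with a time interval of length $\tau\ge\tau_0$. We work in the \emph{units of the slab} when we have mapped it to $[0,1]\times\R$ by a translation and (S3). In these units, (\ref{adm}) holds for $w>\tau^{-\chi}$.

Let $k$ be minimal with $t_k\ge\tau$, and put $\hat g=g_k\tau^{1-\chi}$. Write $L^{\le u}$ for the passage time that uses only weights $\le u$. By Lemma \ref{bulk}, the variable $2^{-k}(L_t^{\varphi_k}-g_kt)$ has a bounded exponential moment and a mean bounded below, for $t\le t_k$. Hence, in the units of the slab,
\begin{equation}\label{low}
\Pro\big(L^{\le2}(p,q)+\En(p,q)<\hat g\,(t-s)-a\big)\le C/a\qquad(0<t-s\le1,\ a>0).
\end{equation}

The \emph{excess} of a path from $(0,x)$ to $(1,y)$ is its value plus $(y-x)^2-\hat g$. Its \emph{chord} is the segment joining its endpoints. Distances to a chord are measured at equal times.

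\begin{lem}\label{cell}
Let $u\ge8$ and let $Q$ be a unit square. Consider the paths across a slab with $(x,y)\in Q$ and all weights $\le u$. The probability that one of them has
\begin{itemize}
\item[(a)] excess at least $a$ is at most $Cu^{-a/(2u)}$;
\item[(b)] nonnegative excess and a weight above $u/2$ is at most $Cu^{1/2-\alpha}$;
\item[(c)] nonnegative excess and a weight above $u/2$ at distance more than $5\sqrt u$ from its chord is at most $Cu^{-8}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\lambda=(\log u)/(2u)$, so that $1/u\le\lambda\le1/(2\sqrt u)$. Truncate first at the rescaled dyadic level that lies in $[\sqrt u,2\sqrt u)$. For these weights, Lemma \ref{bulk}(a) gives $\Lambda\le\hat g+C\log u$. By Lemma \ref{tools}(a), adding the remaining weights up to $u$ costs at most $C\lambda^{-4/3}u^{-1/3}\le C/\lambda$. Therefore
\begin{equation}\label{expmom}
\E\exp\big\{\lambda'\big(L^{\le u}(p,q)+\En(p,q)-\hat g\,(t-s)\big)\big\}\le C\qquad(0<\lambda'\le\lambda,\ t-s\le3).
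\end{equation}

By (S1) we may take $Q=[0,1]^2$. Suppose that a path as in the statement exists. By (\ref{low}), with conditional probability at least $1/2$ it can be prolonged to $(-1,0)$ and $(2,0)$, using weights $\le2$, so that its value is at least its excess plus $3\hat g-C$. Part (a) now follows from (\ref{expmom}).

For (b) and (c), apply the Mecke formula to the heavy point $(t,z)$, and (\ref{expmom}) on both sides of it. The two energy terms sum to at least $z^2$. The probability is thus at most $Cu^{-\alpha}e^{\lambda'u}\int e^{-\lambda'z^2}dz$. For (b), take $\lambda'=1/u$. For (c), take $\lambda'=\lambda$ and integrate over $|z|\ge4\sqrt u$.
\end{proof}

Use (a) with $u=a/6$, and (b) with $2u,4u,\dots$. In the units of the slab we obtain
\begin{equation}\label{up}
\Pro(L_1>\hat g+a)\le Ca^{1/2-\alpha}.
\end{equation}
In the original units, it follows that $\E L_\tau\le C_m\tau\log\tau$ for $\tau\ge\tau_0$.

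\subsection{The heaviest point of a geodesic}
We work in the units of a slab. A \emph{boundary condition} is a pair $\Phi=(F,G)$ of upper semicontinuous functions $\R\to[-\infty,\infty)$, neither identically $-\infty$, such that for some $A>0$
\[
\Theta(x,y):=F(x)+G(y)-(y-x)^2\le A-(x^2+y^2)/A.
\]
No estimate will depend on $A$. A fixed start with a fixed or free end is an example. The \emph{score} of a path from $(0,x)$ to $(1,y)$ is its value plus $F(x)+G(y)$. Let $T$ be the best score, and $T^p$ the best score among paths through a location $p$. A \emph{geodesic} is a path with score $T$.

Geodesics exist. Indeed, prolong a path linearly to $(-1,0)$ and $(2,0)$. Its score is at most a constant, plus its weight, minus a positive multiple of the prolonged energy. By (S2) and (\ref{up}), this expression stays bounded above when the multiple is halved. So the paths with score above any given level have bounded prolonged energy, and can meet only finitely many points. Since $\nu$ has no atoms, all geodesics a.s.\ collect the same set of points. Let $w^*$ be the largest weight in this set, or $0$ if it is empty.

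The same argument shows that the best scores on the two sides of a smaller slab $J$ form a boundary condition for $J$. This boundary condition is independent of the points in $J$, and the restriction to $J$ of a geodesic is a geodesic for it. We call this the \emph{Markov property}.

Normalize $\Phi$ so that $\max\Theta=0$. Define the deficit of a location $p$ by
\[
D(p)=-\max_{x,y}\big[F(x)+G(y)-\En((0,x),p)-\En(p,(1,y))\big]\ge0.
\]
By (\ref{low}),
\begin{equation}\label{low2}
\Pro(T<\hat g-a)\le C/a,\qquad\Pro(T^p<\hat g-D(p)-a)\le C/a,
\end{equation}
and these bounds hold even if only weights $\le2$ are used.

For $u\ge1$, let $\mathcal O_u=\{\Theta\ge-u\}$. Let $\mathcal N(u)$ be the largest size of a subset of $\mathcal O_u$ whose mutual distances are at least $30\sqrt u$. Then $\mathcal O_u$ is covered by $Cu\,\mathcal N(u)$ unit squares. Also, every chord with endpoints in $\mathcal O_u$ stays within $30\sqrt u$ of one of $\mathcal N(u)$ fixed chords.

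For two elements of $\mathcal O_u$ we have
\[
2(x-x')(y-y')=\Theta(x,y)+\Theta(x',y')-\Theta(x,y')-\Theta(x',y)\ge-2u.
\]
If they are $30\sqrt u$ apart and $t\in[0.1,0.9]$, the squared distance between their chords at time $t$ is therefore at least $9u-u/2$. A location within $\sqrt u$ of such a chord has deficit at most $u+u/(t(1-t))\le13u$. Hence
\begin{equation}\label{width}
\big|\{z:D(t,z)\le13u\}\big|\ge2\sqrt u\,\mathcal N(u)\qquad(0.1\le t\le0.9).
\end{equation}

The next lemma says that a large excess is always due to a heavy point. Let $\Sigma(v)$ be the sum of $\mathcal N(u)u^{1/2-\alpha}$ over the powers of two $u\ge v$. It is finite and tends to $0$ as $v\to\infty$, because $\mathcal N$ is bounded for each $\Phi$.

\begin{lem}\label{heavy}
For every boundary condition and every $v\ge1$:
\begin{itemize}
\item[(a)] with probability at least $1-C/v$, every geodesic has excess at most $\max(v,24w^*)$;
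\item[(b)] $\Pro(T>\hat g+v)\le C\,\Sigma(v)+C/v$.
\end{itemize}
\end{lem}

\begin{proof}
We may assume that $v$ is large. A geodesic with endpoints $(x,y)$ and excess $Y$ satisfies $T-\hat g=\Theta(x,y)+Y\le Y$.

(a) It suffices to bound by $C/u$, for $u=v,2v,4v,\dots$, the probability that some geodesic has $u<Y\le2u$ and $w^*\le u/12$.

Suppose first that $\mathcal N(3u)\ge u^4$. By (\ref{width}), the region $\{D\le39u\}$ has area at least $u^4$. Outside probability $e^{-cu}$ it contains a point of weight above $50u$. Choose such a point without looking at the weights $\le2$, and apply (\ref{low2}) to it. Outside probability $C/u$ we get $T-\hat g>2u$, which rules out $Y\le2u$.

Suppose now that $\mathcal N(3u)<u^4$. Outside probability $C/u$ we have $T-\hat g\ge-u$, and then $(x,y)\in\mathcal O_{3u}$. This set is covered by $Cu^5$ unit squares. By Lemma \ref{cell}(a) with truncation level $u/12$, each contributes at most $Cu^{-6}$.

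(b) We may assume that $\Sigma(v)\le1$, so that $\mathcal N(u)\le u^3$ for the powers of two $u\ge v$. By (a), we need only consider the event that $T>\hat g+v$ and $v<Y\le24w^*$. Let $u$ be the power of two with $u/2<24w^*\le u$. Then $u>v$ and $(x,y)\in\mathcal O_u$.

If the heaviest point is within $5\sqrt u$ of the chord, it lies in a deterministic region of area $C\sqrt u\,\mathcal N(u)$. This has probability at most $C\mathcal N(u)u^{1/2-\alpha}$. The opposite case has probability at most $Cu^4\cdot u^{-8}$, by Lemma \ref{cell}(c) with truncation level $u/24$. Now sum over $u$.
\end{proof}

We deduce that a thin slab has little influence on $T$, uniformly in the boundary condition.

\begin{lem}\label{stable}
Cut a slab into $K$ equal slabs $J$, each of original length at least $\tau_0$. Let $T^J$ be the best score after the points in $J$ are resampled. If $\psi$ is the projection of $\R$ onto an interval of length $R\ge1$, then
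\[
\frac1K\sum_J\E|\psi(T)-\psi(T^J)|\le CRK^{-1/4}.
\]
\end{lem}

\begin{proof}
Let $\zeta=K^{-1/4}$, which we may assume small, and let $\bar w=\max(w^*,1)$. The bounds (\ref{adm}) hold for $w>\zeta$. We first show that
\begin{gather}
\E\,\#\{\text{points of the geodesic with weight}>\zeta\bar w\}\le4\zeta^{-\alpha},\label{count}\\
\Pro(w^*>1,\ z<T\le z+26\zeta w^*)\le C\zeta\qquad\text{for every }z\in\R.\label{anti}
\end{gather}
A new point of weight $w$ at $p$ joins the geodesic when $w>T-T^p$. Let $u_p$ be the maximum of $1$, of $T-T^p$, and of the weights on the best path through $p$. Up to null sets, $w>u_p$ means that the new point becomes the heaviest point of the geodesic and $w>1$. The Mecke formula gives
\begin{equation}\label{one}
\int\E\,\nu((u_p,\infty))\,dp=\Pro(w^*>1)\le1.
\end{equation}
To be counted in (\ref{count}), the new point needs $w>\zeta u_p$. This range has measure at most $4\zeta^{-\alpha}\nu((u_p,\infty))$. To be the heaviest point in (\ref{anti}), it needs $w>u_p$ and $(1-26\zeta)w\le z-T^p<w$. This range has measure at most $C\zeta\,\nu((u_p,\infty))$. Both claims now follow from (\ref{one}).

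After resampling $J$, keep the old geodesic outside $J$ and reconnect it optimally inside. Let $w_J^*$ be the largest weight it collected in $J$. Apply Lemma \ref{heavy}(a) to the old points in $J$, using the Markov property, and (\ref{low}) to the new ones, both in the units of $J$. Outside probability $C\zeta$,
\[
T-T^J\le24w_J^*+2K^{1/4-\chi}\le24w^*_J+2\zeta.
\]
By (\ref{count}), the average over $J$ of $\Pro(w^*_J>\zeta\bar w)$ is at most $4\zeta^{-3}/K=4\zeta$. Since $T$ and $T^J$ are exchangeable, the quantity to be estimated is at most
\[
CR\zeta+2\,\E\big[\psi(T)-\psi(T-26\zeta\bar w)\big].
\]
The event $w^*\le1$ contributes at most $26\zeta$ to the expectation. On its complement, integrate (\ref{anti}) over $z$ in the range of $\psi$.
\end{proof}

Let $\E_J$ denote integration over the points in $J$. We will use Lemma \ref{stable} in the following form. Let $T^1,T^2$ be best scores across the slab, for boundary conditions that are independent of its points. Let $W\ge1$. Let $h:\R\to[-1,1]$ be $1/W$-Lipschitz, and constant on each of $(-\infty,-2W]$ and $[2W,\infty)$. Suppose that $\Pro(|T^2-z|>aW)\le C/a$ for all $a\ge1$, where $z$ is determined by the outside of the slab. Then $H=h(T^1-T^2)$ satisfies
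\begin{equation}\label{infl}
\frac1K\sum_J\E|H-\E_JH|\le CK^{-1/8}.
\end{equation}
To see this, let $\psi$ project onto the interval of center $z$ and radius $(a+2)W$. Outside probability $C/a$, we have $H=h(\psi(T^1)-\psi(T^2))$. So the left side is at most $C/a+CaK^{-1/4}$, and we take $a=K^{1/8}$.

\subsection{Loss of memory along a geodesic}
Fix $\sigma\ge\tau_0$, and cut time into \emph{blocks} of length $\sigma$. Fix a measurable function $\vartheta$ from finite sets of weights to $[0,1]$. For a union of blocks $I$, let $X(I)$ be the sum over its blocks of $\vartheta$, applied to the weights that the geodesic collects in the block.

A slab of \emph{generation $n$} consists of $3^n$ consecutive blocks. Let $\mathcal I_n$ be the smallest closed interval containing the numbers $3^{-n}\E_\Phi X(I)$, where $I$ has generation $n$ and $\Phi$ runs over all boundary conditions for $I$. The Markov property gives $\mathcal I_{n+1}\subset\mathcal I_n\subset[0,1]$. Let $\osc_n$ be the length of $\mathcal I_n$, and set $\osc_{-1}=1$.

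\begin{prop}\label{mix}
There is an absolute constant $\kappa\in(0,1/32]$ such that $\osc_n\le3^{-\kappa n}$ for all $n$.
\end{prop}

The proof relies on two lemmas. For a slab $I$ of generation $n$ and a bounded random variable $H$, let $\iota_j(H)$ be the average of $\E|H-\E_JH|$ over the $3^{n-j}$ slabs $J$ of generation $j$ that partition $I$.

\begin{lem}\label{cov}
Let the boundary condition be independent of the points in $I$, and let $b\in\mathcal I_n$. Then
\[
\big|\E\big[(3^{-n}X(I)-b)H\big]\big|\le\osc_n\E|H|+\sum_{j=0}^n\osc_{j-1}\,\iota_j(H).
\]
\end{lem}

\begin{proof}
A block $J_0$ lies in a chain $J_0\subset J_1\subset\dots\subset J_n=I$ of slabs of successive generations. Write
\[
H=\E_IH+\sum_{j<n}(\E_{J_j}H-\E_{J_{j+1}}H)+(H-\E_{J_0}H).
\]
Multiply by $X(J_0)-b$ and sum over the blocks. In the term of index $j$, group the blocks with the same $J_j$. The factor $\E_{J_j}H-\E_{J_{j+1}}H$ does not depend on the points in $J_j$, and its $L^1$ norm is at most $\E|H-\E_{J_{j+1}}H|$. By the Markov property, $|\E_{J_j}X(J_j)-3^jb|\le3^j\osc_j$. The term $\E_IH$ is treated in the same way. For the last term, use $|X(J_0)-b|\le1$.
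\end{proof}

The second lemma is the Doeblin step. Let $I$ have generation $n$ and lie in a slab $U$ at most three times as long. In the units of $U$, a \emph{window} is a time interval in $[0.1,0.9]$, of length at least $1/5$ and disjoint from $I$. For a location $p$ in the window, $\E_{\Phi,p}$ refers to the best path across $U$ through $p$. Put
\[
\Omega_n=\sum_{j=0}^n3^{-(n-j)/16}\osc_{j-1}.
\]

\begin{lem}\label{pin}
For each $\eta\in(0,1/2)$ there is $\rho>0$, depending only on $\eta$, with the following property. For every window and every boundary condition $\Phi$ for $U$, there are $b\in\mathcal I_n$ and a probability measure $\varpi$ on locations in the window such that
\[
\Big|3^{-n}\E_\Phi X(I)-(1-\rho)b-\rho\int3^{-n}\E_{\Phi,p}X(I)\,\varpi(dp)\Big|\le C\rho\sqrt\eta\,\Omega_n.
\]
The time marginal of $\varpi$ depends only on $\eta$, on the window, and on the side of $I$ on which the window lies.
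\end{lem}

\begin{proof}
By time reversal, assume that the window comes before $I$.

\emph{Choice of a pin.} Let $v$ be the smallest power of two with $v\ge1/\eta$ and $\Sigma(v)\le\eta$. By minimality, and since $\mathcal N\ge1$, we have $\Sigma(v/2)\ge\eta^3$. Set $W(p)=3(D(p)+v)$. Lemma \ref{heavy}(b) and (\ref{low2}) give
\begin{equation}\label{wins}
\Pro(T-T^p>W(p))\le C\eta.
\end{equation}
For each time $t$ in the window, (\ref{width}) gives
\[
\int W(t,z)^{-\alpha}dz\ge c\sum_{u}u^{-\alpha}\big|\{z:D(t,z)\le13u\}\big|\ge c\,\Sigma(v/2)\ge c\eta^3,
\]
where $u$ runs over the powers of two $u\ge v/2$.

By (\ref{adm}), the intensity of $\Pi$ dominates
\[2^{-4}W(p)^{-\alpha-1}\indi_{W(p)<w<2W(p)}\,dp\,dw.\]
Restrict this measure to the window, and multiply it by a function of time with values in $[0,1]$. We can arrange that its time marginal is uniform, with a total mass $\rho'\in(0,1]$ that depends only on $\eta$. Write $\Pi$ as the union of a Poisson process with this intensity, whose points we call marked, and an independent remainder. Let $\rho=1-e^{-\rho'}$.

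With probability $1-\rho$ there is no marked point. This event is determined outside $I$, so the conditional mean $b$ of $3^{-n}X(I)$ lies in $\mathcal I_n$.

Otherwise, let $(p,w)$ be the earliest marked point, and let $\varpi$ be the law of $p$. Its time marginal is a truncated exponential law, as required. Given $p$, the weight $w$ is uniform on $[W,2W]$, where $W=W(p)$. It is independent of the configuration $\Pi'$ of all the other points. The law of $\Pi'$ is that of $\Pi$ conditioned to have no marked point before $p$. In particular it is unchanged after the time of $p$, and its density with respect to the law of $\Pi$ is at most $e$.

\emph{The error when the pin is missed.} Fix $p$, and compute $T$ and $T^p$ in $\Pi'$. Let $X^0$ and $X^p$ be the values of $3^{-n}X(I)$ for the corresponding optimal paths. The geodesic in $\Pi$ follows the second path when $w>T-T^p$, and the first when $w<T-T^p$. Averaging over $w$, the conditional mean of $3^{-n}X(I)$ equals
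\[
\E X^p+\E[(X^0-X^p)H],\qquad H=\min\Big(1,\Big(\frac{T-T^p}{W}-1\Big)_+\Big).
\]
The first term is exactly $3^{-n}\E_{\Phi,p}X(I)$. By (\ref{wins}), $\E H\le C\eta$.

To apply (\ref{infl}), we need a tail bound for $T^p$. Write $p=(t,z)$, and let $x_0$ be an optimal start in the definition of $D(p)$. If $y$ is within $u$ of maximizing $G(y)-\En(p,(1,y))$, then
\[
-D(p)-u\le\Theta(x_0,y)-\frac{(z-(1-t)x_0-ty)^2}{t(1-t)}.
\]
Since $\Theta\le0$ and $t\ge0.1$, for $u\ge W$ all such $y$ lie in an interval of length $C\sqrt u$. So the problem on the slab $[t,1]$ with fixed start $p$ has $\mathcal N(u)\le C$ for $u\ge W$. The change of units is by a bounded factor. By Lemma \ref{heavy}(b) and (\ref{low2}), its best score is within $aW$ of a constant, outside probability $C/a$. The part of $T^p$ before time $t$ is determined outside $I$.

Thus (\ref{infl}) applies in the slab $I$, and
\[
\iota_j(H)\le C\min\big(\eta,3^{-(n-j)/8}\big)\le C\sqrt\eta\;3^{-(n-j)/16}.
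\]
Apply Lemma \ref{cov} to $X^0$ and to $X^p$, with the same centering. This gives $|\E[(X^0-X^p)H]|\le C\sqrt\eta\,\Omega_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mix}]
Let $U=[0,1]$ have generation $n+1$, and let $I$ be its middle third. Apply Lemma \ref{pin} with parameters $\eta_1,\rho_1$ and the window $[0.1,0.3]$. For each resulting $p$, apply it again to the slab from the time of $p$ to time $1$, with fixed start $p$, parameters $\eta_2,\rho_2$ and the window $[0.7,0.9]$.

A fraction $\rho=\rho_1\rho_2$ of the mean of $X(I)$ now comes from geodesics between two fixed locations $p$ and $q$. By (S1), that mean depends only on the times of $p$ and $q$. The joint law of these times does not depend on $\Phi$. So this part cancels when two boundary conditions are compared. Each outer third has normalized mean in $\mathcal I_n$. We conclude that
\[
3\osc_{n+1}\le2\osc_n+(1-\rho)\osc_n+C\rho\big(\sqrt{\eta_2}+\sqrt{\eta_1}/\rho_2\big)\Omega_n .
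\]

If $\kappa\le1/32$ and $\osc_j\le3^{-\kappa j}$ for all $j\le n$, then $\Omega_n\le C'3^{-\kappa n}$ with $C'$ absolute. Choose first $\eta_2$, and then $\eta_1$, so that $CC'(\sqrt{\eta_2}+\sqrt{\eta_1}/\rho_2)\le1/2$. This fixes an absolute $\rho>0$ and gives $\osc_{n+1}\le(1-\rho/6)3^{-\kappa n}$. The induction closes for any $\kappa\in(0,1/32]$ with $3^{-\kappa}\ge1-\rho/6$.
\end{proof}

\subsection{Proof of Proposition \ref{trunc}}
Define $\alpha_0$ by $1-\chi=\kappa/10$. We may assume that $\tau\ge\tau_0$. Write $\tau=3^n\sigma$ with $\tau_0\le\sigma<3\tau_0$.

Call a point light if its weight is at most $1$. For $\theta\in[0,1]$, let $T_\theta$ be the passage time with the light weights multiplied by $\theta$. For $\theta>0$ this is again an $m$-admissible model. We have $T_1=T$ and $T_0=T'$. The function $\theta\mapsto T_\theta$ is a maximum of finitely many affine functions. Its derivative is the total original weight $N_\theta$ of the light points on the geodesic. Write $N_\theta=\sum_iN^i$, a sum over blocks.

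\emph{Capping the blocks.} We claim that, for every $\ell\ge1$,
\begin{equation}\label{cap}
\E\sum_i(N^i-\ell)_+\le C_m\,\ell^{-1/2}\,\tau\log^3\tau .
\end{equation}
Let $B=\sum_iB^i$ be the energy of the geodesic. Its value is nonnegative, so its weight is at least $B$. Prolonging it to $(2\tau,0)$ adds at most $B$ to the energy. So $B/2$ is at most the passage time from $o$ to $(2\tau,0)$ with energies divided by $4$. By (S2) and (\ref{up}), $\E B\le C_m\tau\log\tau$.

Let $n_{ij}$ be the number of light points in block $i$ with position in $[j,j+1)$. These are Poisson variables with mean at most $C_m$. A union bound shows that every moment of $R=\sup_{i,j}n_{ij}/\log(\tau+|j|)$ is bounded uniformly in $\tau$. The geodesic stays within distance $\sqrt{\tau B}$ of $0$, and its range in block $i$ has length at most $\sqrt{\sigma B^i}$. Hence $N^i\le C_mR\log(\tau+B)(1+\sqrt{B^i})$. By concavity,
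\[
\sum_i(N^i)^{3/2}\le C_mR^{3/2}\,\tau(\log\tau)^{3/2}(1+B/\tau)^{7/8}.
\]
H\"older's inequality and $(N-\ell)_+\le\ell^{-1/2}N^{3/2}$ give (\ref{cap}).

Take $\ell=\tau^{\kappa/2}$, and let $X=\sum_i\min(N^i/\ell,1)$. This is an observable of the type considered in Proposition \ref{mix}. By (\ref{cap}), $\E|N_\theta-\ell X|\le C_m\tau^{1-\kappa/5}$.

\emph{Fluctuations.} Let $h$ be the odd function equal to $\min(z,2-z)_+$ for $z\ge0$. Let $\Psi(z)=\int_0^zh$, so that $\Psi(z)\ge\frac12\min(z^2,1)$. Put
\[V_\theta=\tau^{-\chi}\big(T_\theta-T_1-\E(T_\theta-T_1)\big).\]
Since $V_1=0$,
\[
\E\Psi(V_0)=-\tau^{-\chi}\int_0^1\operatorname{Cov}\big(h(V_\theta),N_\theta\big)\,d\theta .
\]
Lemma \ref{stable} holds for both $T_\theta$ and $T_1$. Our two boundary conditions have $\mathcal N\le C$, so Lemma \ref{heavy}(b) and (\ref{low2}) give the tail bound needed for $T_1$. Thus $H=h(V_\theta)$ satisfies (\ref{infl}). By Lemma \ref{cov} with $b=3^{-n}\E X$, and Proposition \ref{mix}, we get $|\operatorname{Cov}(H,X)|\le C3^{(1-\kappa)n}$. For $\alpha\le\alpha_0$ it follows that
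\[
\|V_0\|^2\le C_m\tau^{-\chi}\big(\ell\tau^{1-\kappa}+\tau^{1-\kappa/5}\big)\le C_m\tau^{-\kappa/10}.
\]

\emph{The mean.} Write $\mu_\theta(\tau)=\E N_\theta/\tau$, and let $\tau'\in[\tau^2,\tau^4]$. Use the same $\sigma$ and $\ell$ on $[0,\tau']$. The proof of (\ref{cap}) allows an incomplete last block. Cut $[0,\tau']$ into slabs of length $\tau$ and one shorter piece, whose capped contribution is at most $C\ell\tau$. By the Markov property and (\ref{cap}), both $\mu_\theta(\tau)$ and $\mu_\theta(\tau')$ lie within $C_m\tau^{-\kappa/5}$ of the interval $(\ell/\sigma)\mathcal I_n$. Therefore
\[|\mu_\theta(\tau)-\mu_\theta(\tau')|\le C_m\tau^{-\kappa/5},\]
whichever type of endpoint is used in either problem. Apply this along $\tau,\tau^2,\tau^4,\dots$. We find that $\mu_\theta(\tau)$ converges, at rate $C_m\tau^{-\kappa/5}$, to a limit $\mu_\theta$ that does not depend on the type of endpoint. The proposition follows with $\cc=\int_0^1\mu_\theta\,d\theta$ and $\delta=\kappa/20$. \qed

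\section{The scaling limit when $2\le\alpha\le\alpha_0$.}\label{limit}

\begin{proof}[Proof of Theorem \ref{thm1}]
Suppose that $\epsilon/2\le\epsilon'<\epsilon$. By (S3), the model with cutoff $\epsilon'$ becomes $8$-admissible when $\epsilon$ is rescaled to $1$, so Proposition \ref{trunc} applies. For general $\epsilon'<\epsilon$, add these estimates over the levels $\epsilon,\epsilon/2,\epsilon/4,\dots$. We find that
\[\cc(\epsilon',\epsilon)=\lim_{\tau\to\infty}\tau^{-1}\E(L^{\epsilon'}_\tau-L^\epsilon_\tau)\]
exists. We also find, for $\tau=t-s$ and $\epsilon\le\tau^\chi$, that
\begin{equation}\label{cauchy}
\Big\|\frac{L^{\epsilon'}(p,q)-L^{\epsilon}(p,q)-\cc(\epsilon',\epsilon)\tau}{\tau^\chi}\Big\|\le C\Big(\frac{\epsilon}{\tau^\chi}\Big)^\delta.
\end{equation}
The same bound holds for the mean of this variable. General endpoints reduce to those of Proposition \ref{trunc} by (S1).

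The function $\cc$ is nonnegative and additive over adjacent intervals. By (S3) it is homogeneous of degree $1-1/\chi$. Hence
\[
\cc(\epsilon',\epsilon)=\gamma\int_{\epsilon'}^\epsilon u^{-1/\chi}\,du\qquad\text{for some }\gamma\ge0.
\]
For $\chi<1$, this holds because $\cc(\epsilon,\infty)$ is finite and homogeneous. For $\chi=1$, it is the monotone solution of Cauchy's equation. Now (\ref{cauchy}) says that the renormalized passage times are Cauchy in probability, which proves the convergence.

Next take $\tau=1$ and $\epsilon$ small. By (\ref{low}) and (\ref{up}), $\E L^\epsilon_1=\hat g+O(1)$. By the bound on the mean, $\E L^\epsilon_1=\cc(\epsilon,1)+O(1)$. So (\ref{up}) gives the upper bound on the tail of $\cL$. For the lower bound, let $a$ be large. With probability at least $ca^{1/2-\alpha}$, the box $[1/3,2/3]\times[-\sqrt a,\sqrt a]$ contains a weight above $10a$. The two segments through it have energy at most $5a$. By (\ref{low}) and independence, $L^\epsilon_1\ge\hat g+4a$ with conditional probability at least $1/2$.

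Finally, suppose that $\gamma=0$. Then $L^\epsilon_t$ increases to an integrable limit $L^0_t$. This limit is nonnegative and not constant, and $L^0_2$ has the law of $2^\chi L_1^0$. But $L_2^0$ is at least the sum of two independent copies of $L^0_1$. Taking means, this is impossible if $\chi<1$. If $\chi=1$ it forces equality. Then $L^0_1$ has the law of the average of $2^j$ independent copies, for every $j$, and is constant by the law of large numbers. So $\gamma>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\hat L$ be the passage time rescaled by (S3) with $\tau=n$. Let $\hat L^\epsilon$ use only the rescaled weights above $\epsilon$. The rescaled density $f_n$ satisfies $f_n(w)/(\alpha w^{-\alpha-1})\to1$, uniformly on $w>\epsilon$.

We realize all the processes on one space. Take a Poisson process of points $(t,x,w,z)$, with $z>0$ and Lebesgue intensity, and keep those with $z<f_n(w)$, respectively $z<\alpha w^{-\alpha-1}$. Sandwich the intensity above $\epsilon$ between $(1\pm\eta)\alpha w^{-\alpha-1}$. Only finitely many points of the larger process can matter. Hence $\hat L^\epsilon(p,q)\to L^\epsilon(p,q)$, almost surely and in $L^1$.

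Choose $u_0$ such that the inequalities in (\ref{adm}) hold for $w>u_0$. For $u\ge u_0$, apply Proposition \ref{trunc} at the levels $u,u/2,\dots$, stopping at the level in $[u_0,2u_0)$. The parameter $m$ stays bounded. Let $\cc(u)$ be the sum of the resulting constants. It is the limiting mean gain per unit time due to the weights $\le u$. As in (\ref{cauchy}),
\[
\lim_{\epsilon\to0}\,\limsup_{n\to\infty}\big\|\hat L(p,q)-\hat L^\epsilon(p,q)-(t-s)\,n^{1-\chi}\cc(\epsilon n^\chi)\big\|=0.
\]

For fixed $\epsilon$, the number $n^{1-\chi}(\cc(n^\chi)-\cc(\epsilon n^\chi))$ is the limit of $\E(\hat L^\epsilon_\tau-\hat L^1_\tau)/\tau$ as $\tau\to\infty$. By Proposition \ref{trunc}, this limit is uniform in large $n$. So the number tends to $\cc(\epsilon,1)$ as $n\to\infty$. Set $a_n=n\,\cc(n^\chi)$. Letting $n\to\infty$ and then $\epsilon\to0$, Theorem \ref{thm1} gives the stated convergence, in probability under our coupling.
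\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
For $\alpha>2$ we have $\sum r_k<\infty$. So $g$ is finite, by Lemma \ref{bulk}(a) and monotone convergence. The difference $g-\cc(u)$ is the time constant of the weights above $u$. For the exact power law, this time constant is homogeneous in $u$ by (S3), and so equals $\gamma\int_u^\infty w^{-1/\chi}dw$. By (S1)--(S3), multiplying the intensity by a factor close to $1$ multiplies it by a factor close to $1$. By sandwiching, $gn-a_n=(\gamma\chi/(1-\chi)+o(1))n^\chi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Use the rescaled and coupled processes, and fix $t\in(0,1)$. Let $T(\theta)$ be the maximum, over paths from $o$ to $(1,0)$, of the value plus $\theta\pi(t)$. With $k(s)=\frac12\min(s,t)(1-\max(s,t))$, we have
\[
\int\pi'^2-\theta\pi(t)=\int(\pi-\theta k)'^2-\theta^2t(1-t)/4.
\]
So $T(\theta)-\theta^2t(1-t)/4$ is the passage time in an environment sheared by $\theta k$. After the same centering, it converges in probability for every $\theta$.

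For $\theta>0$, the position of the geodesic at time $t$ lies between $(T(0)-T(-\theta))/\theta$ and $(T(\theta)-T(0))/\theta$. Both bounds converge in probability, and their difference has mean $\theta t(1-t)/2$. Hence the position converges in probability, to the derivative at $0$ of the limiting convex function.

If this limit were a constant, it would be $0$ by symmetry. The derivative at each $\theta$ would then be $\theta t(1-t)/2$ almost surely, so $\cL(o,(1,0))$ would be invariant under the shears $\theta k$. These shears act on the Poisson process in $(0,1)\times\R$ in a mixing way. Thus $\cL(o,(1,0))$ would be constant, contrary to Theorem \ref{thm1}.
\end{proof}

\section{Directed polymers when $2\le\alpha\le\alpha_0$.}\label{polymer}

We prove Theorem \ref{thm3}. As in Regime 3 of \cite{BT}, each targeted site costs the walk about $\frac12\log n$. Write $\beta=\beta_n$ and $b=b_n$, and set
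\[
\ell=\tfrac12\log n,\qquad\epsilon=\ell/b,\qquad h=\sqrt{2nb}.
\]
Then $\epsilon\to0$ and $\epsilon\ge\frac12(\log n)^{-1/10}$. Call a site heavy if $\beta\omega>\ell$. This has probability $\varrho=2\epsilon^{-\alpha}/(nh)$. We consider only sites $(i,x)$ with $i+x$ even, and represent a heavy one by the point $(i/n,x/h,\beta\omega/b)$.

Let $V$ be the passage time from $o$ to $(1,*)$ for the Poisson process with weight density $\alpha w^{-\alpha-1}\indi_{w>\epsilon}$, where a point earns $w-\epsilon$. By (S3), this model is a rescaling of the one with density $\alpha(1+w)^{-\alpha-1}$. By Theorem \ref{thm2}, $V$ converges in distribution to $\cL(o,(1,*))$ after centering. So it suffices to find a coupling under which
\begin{equation}\label{goal}
\log Z_n=n\beta\,\E\omega+bV+o(b)\qquad\text{in probability.}
\end{equation}

\emph{The heavy sites.} Let $A=\epsilon^{-3}$. In either model, the total rescaled heavy weight in the strip $|x|\le2^{j+1}A$ has mean at most $C2^jA\epsilon^{-2}$. With probability going to one, it is at most $4^jA^2/2$ for every $j\ge0$. On this event the maximizer for $V$ stays in the box $|x|\le A$. Also $\mathbf P(\max_i|S_i|>2^jAh)\le2e^{-4^jA^2b}$. So the walks that leave the box contribute at most $C$ to the partition function $Z_n^{\rm heavy}$ that counts only heavy sites.

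The box contains at most $C\epsilon^{-6}$ heavy sites on average. With probability going to one, it contains at most $\epsilon^{-7}$ of them, and their rescaled times are at least $\epsilon^{13}$ apart from each other and from $0$. Since $\epsilon^{-6}\varrho\to0$, we can couple them with the Poisson points in the box, with equal weights and displacements $O(1/h)$. The local limit theorem gives, for $\epsilon^{13}n\le j\le n$ and $|y|\le2Ah$ of the right parity,
\[
\log\mathbf P(S_j=y)=-\ell-y^2/(2j)+O(\log(1/\epsilon)).
\]
We have $\epsilon^{-7}\log(1/\epsilon)=o(b)$. Maximizing over the sets $\Gamma$ of heavy sites in the box, we obtain
\begin{equation}\label{sets}
\max_\Gamma\Big(\beta\sum_{z\in\Gamma}\omega(z)+\log\mathbf P(S\text{ visits all of }\Gamma)\Big)=bV+o(b).
\end{equation}
There are $e^{o(b)}$ such sets, and $V\ge0$. Hence $\log Z_n^{\rm heavy}\le bV+o(b)$.

\emph{The other sites.} Let $\omega'$ have the law of $\omega$ conditioned on $\beta\omega\le\ell$. Since $\beta=n^{-3/(2\alpha)+o(1)}$ and $\alpha\le5/2$, we have $n\beta^2\E\omega'^2\to0$. Also $0\le n\beta(\E\omega-\E\omega')\le Cn\varrho\ell\to0$, and
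\[
n\,\E\big[e^{\beta\omega};\,1<\beta\omega\le\ell\big]\le Cn\varrho\,e^{\ell}/\ell\le C\epsilon^{-3}\ell^{-3/2}\to0.
\]
Thus $n\log\E e^{\beta\omega'}\le n\beta\,\E\omega+o(1)$. Given the heavy sites and their weights, the mean of $Z_n$ is at most $e^{n\beta\E\omega+o(1)}Z_n^{\rm heavy}$. Markov's inequality gives the upper bound in (\ref{goal}).

For the lower bound, keep only the walks that visit an optimal set $\Gamma$ in (\ref{sets}). Off $\Gamma$, bound the environment below by independent copies of $\omega'$, which can be taken independent of the heavy sites. Apply Jensen's inequality under the law of the conditioned walk. Then $\log Z_n$ is at least the left side of (\ref{sets}) plus a linear combination of these copies. This combination has conditional mean $(n-|\Gamma|)\beta\,\E\omega'=n\beta\,\E\omega+o(1)$, and conditional variance at most $n\beta^2\E\omega'^2=o(1)$. This proves (\ref{goal}), and with it Theorem \ref{thm3}. \qed

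\begin{thebibliography}{99}
\bibitem{Ale} K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, \emph{Ann. Probab.} 25 (1997).
\bibitem{ABP} A. Auffinger, G. Ben Arous, S. P\'ech\'e, Poisson convergence for the largest eigenvalues of heavy tailed random matrices, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45 (2009).
\bibitem{AL} A. Auffinger, O. Louidor, Directed polymers in a random environment with heavy tails, \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{BCK} Y. Bakhtin, E. Cator, K. Khanin, Space-time stationary solutions for the Burgers equation, \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{BSV1} J. Baslingker, D. Spivak, B. Vir\'ag, The shape function of last passage percolation up to constants, arXiv:2611.24319.
\bibitem{BSV2} J. Baslingker, D. Spivak, B. Vir\'ag, Sharp integral condition for linear growth of greedy lattice animals, arXiv:2611.24341.
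\bibitem{BT} Q. Berger, N. Torri, Directed polymers in heavy-tail random environment, \emph{Ann. Probab.} 47 (2019), arXiv:1802.03355.
\bibitem{BT2} Q. Berger, N. Torri, Entropy-controlled last-passage percolation, \emph{Ann. Appl. Probab.} 29 (2019).
\bibitem{BBP} G. Biroli, J.-P. Bouchaud, M. Potters, Extreme value problems in random matrix theory and other disordered systems, \emph{J. Stat. Mech.} (2007), P07019.
\bibitem{DZ} P. S. Dey, N. Zygouras, High temperature limits for $(1+1)$-dimensional directed polymer with heavy-tailed disorder, \emph{Ann. Probab.} 44 (2016).
\bibitem{GGN} S. Ganguly, V. Ginsburg, K. Nam, Last passage percolation in hierarchical environments, arXiv:2411.08018.
\bibitem{GHP} N. Gozlan, R. Herry, G. Peccati, Transport inequalities for random point measures, \emph{J. Funct. Anal.} 281 (2021).
\bibitem{HM} B. Hambly, J. B. Martin, Heavy tails in last-passage percolation, \emph{Probab. Theory Related Fields} 137 (2007).
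\bibitem{Kru} J. Krug, Kinetic roughening by exceptional fluctuations, \emph{J. Physique I} 1 (1991).
\bibitem{LP} G. Last, M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2017.
\bibitem{MSZ} J. B. Martin, A. Sly, L. Zhang, Convergence of the environment seen from geodesics in exponential last-passage percolation, arXiv:2106.05242.
\bibitem{Mau} B. Maurey, Some deviation inequalities, \emph{Geom. Funct. Anal.} 1 (1991).
\bibitem{Zha} Y.-C. Zhang, Growth anomaly and its implications, \emph{Physica A} 170 (1990).
\end{thebibliography}

\end{document}
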